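\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\B}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Avg}{\operatorname{Avg}}
\newcommand{\sep}{\operatorname{sep}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Finite quotients of rank one groups are not super-expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the finite quotients of a hyperbolic group, taken along any residual sequence, embed coarsely into a uniformly convex Banach space. The same holds for lattices in products of rank one groups. Thus property (T) does not suffice to produce super-expanders, and an irreducible lattice in a semisimple Lie group produces them exactly when the Lie group has a simple factor of higher rank.

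We also prove that, for every $k$, all the Cayley graphs with $k$ generators of all the groups $\PSL_2(\mathbb{F})$ embed coarsely into one uniformly convex space, with common control functions. Hence no choice of boundedly many generators turns these groups into super-expanders.

Both results follow from a local-to-global principle, which transfers a deformation of the trivial representation of a group to every group that agrees with it on a large ball.
\end{abstract}

\maketitle

\section{Introduction}

Let $\B$ be a real Banach space, and let $(V_i,E_i)$ be finite connected graphs of bounded degree with $|V_i| \to \infty$. They form an \emph{$\B$-expander family} if there is a constant $C$ such that for every $i$ and every $f : V_i \to \B$,
\begin{equation}
\label{poincare}
\frac{1}{|V_i|^2} \sum_{u,v \in V_i} \Vert f(u) - f(v) \Vert^2 \leq \frac{C}{|V_i|} \sum_{\{u,v\} \in E_i} \Vert f(u) - f(v) \Vert^2 .
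\end{equation}
They form a \emph{super-expander family} if this holds for every uniformly convex $\B$.

At the other extreme, a family of graphs \emph{embeds equi-coarsely} into $\B$ if there is a function $\omega$ tending to infinity such that each graph has a $1$-Lipschitz map $f$ to $\B$ with $\Vert f(u) - f(v) \Vert \geq \omega(d(u,v))$. In a large graph of bounded degree most pairs of vertices are far apart. So such an embedding rules out \eqref{poincare}, and its variants with other exponents, along every subsequence.

The first super-expanders were found by V.~Lafforgue \cite{Laf08}, as finite quotients of lattices in $\SL_3$ over non-Archimedean local fields. Mendel and Naor \cite{MN14} gave a combinatorial construction. By further work of Liao \cite{Lia14}, Oppenheim \cite{Opp22}, and de Laat and de la Salle \cite{dLdlS23}, the finite quotients of every higher rank lattice are super-expanders. Oppenheim \cite{Opp23} then proved the fixed point property on uniformly convex spaces for Steinberg groups of rank at least $2$, other than $C_2$, over finitely generated commutative rings. It follows that for fixed $n \geq 3$ the groups $\SL_n(\mathbb{F})$, with $\mathbb{F}$ ranging over all finite fields, are super-expanders for suitable generating sets of bounded size \cite[Theorem 1.6]{Opp23}.

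All these algebraic constructions use higher rank, whereas classical expanders do not need it. Margulis's argument uses only property (T), which also holds for lattices in $\Sp(n,1)$, $n \geq 2$, and for many other hyperbolic groups. The groups $\SL_2(\mathbb{F})$ are expanders for suitable generators \cite{KLN06,Lub11}. In its broadest form, the question of whether this difference is real asks if every expander is a super-expander (see \cite{MN14,dLdlS23}). We address two sharper forms. Is property (T) enough to produce super-expanders? Can a good choice of generators make up for the lack of higher rank? We show that both answers are negative.

A sequence of finite index normal subgroups $\Gamma_i$ of $\Gamma$ is \emph{residual} if each non-trivial element lies in only finitely many of them. Our first main result is:

\begin{theorem}
\label{hyperbolic thm}
Let $\Gamma$ be a hyperbolic group, or a finitely generated discrete subgroup of a finite product of rank one simple groups over local fields. For every finite generating set of $\Gamma$ and every residual sequence $(\Gamma_i)$, the Cayley graphs of the groups $\Gamma/\Gamma_i$ embed equi-coarsely into a uniformly convex Banach space.
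\end{theorem}

Lattices in $\Sp(n,1)$ are finitely generated and residually finite, so we obtain:

\begin{corollary}
\label{T coro}
There are groups with property (T) whose finite quotients, along any residual sequence, are expanders but not super-expanders. Every lattice in $\Sp(n,1)$, $n \geq 2$, is such a group.
\end{corollary}

Together with \cite{dLdlS23}, the theorem determines which lattices give super-expanders:

\begin{corollary}
\label{lattice coro}
Let $H$ be a connected semisimple Lie group with finite center and no compact factors. Let $\Gamma < H$ be an irreducible lattice and $(\Gamma_i)$ a residual sequence. The Cayley graphs of the groups $\Gamma/\Gamma_i$ form a super-expander family if and only if $H$ has a simple factor of real rank at least $2$.
\end{corollary}

In our second main result the generators are arbitrary, and need not come from any one infinite group.

\begin{theorem}
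\label{SL2 thm}
For every $k$ there is a uniformly convex Banach space $\B$ with the following property. The Cayley graphs of all subgroups of $\SL_2(\mathbb{K})$ and $\PSL_2(\mathbb{K})$, over all fields $\mathbb{K}$ and with respect to all generating sets of size at most $k$, embed equi-coarsely into $\B$.
\end{theorem}

Thus infinitely many groups $\SL_n(\mathbb{F})$, with $n$ fixed, can be made into super-expanders if and only if $n \geq 3$. In particular, the theorem of Kassabov, Lubotzky and Nikolov \cite{KLN06} on finite simple groups as expanders has no analogue for super-expanders.

The proofs have two components: a local-to-global principle, and the construction of the local data to which it applies.

\subsection{The local-to-global principle}

The local data form what we call a \emph{deformation} (Definition \ref{deformation def}). Roughly, this is a family of isometric representations $\pi_z$, $z>0$, on spaces with uniform smoothness bounds. The representations approach the trivial one as $z \to 0$, and $\pi_z$ has a matrix coefficient of the form $e^{-z\psi}$ for a fixed function $\psi$ that does not grow too slowly. Theorem \ref{local to global thm} says that a deformation of $\Gamma$ yields, at each scale, embeddings of all groups that agree with $\Gamma$ on a large enough ball.

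The representations $\pi_z$ do not descend to such a group $G$. However, a function on $G$ with boundedly many atoms splits into distant clusters, and each cluster can be lifted to $\Gamma$. We measure these functions with the norms coming from the $\pi_z$, and we measure all other functions with an $\ell^q$ norm. The two regimes are joined by a truncated form of the Lions--Peetre interpolation method \cite{LP64}. To see that the resulting norm separates distant points, we need a \emph{summable} test function that is controlled by the slowly decaying coefficients $e^{-z\psi}$. It is provided by the three lines theorem.

\subsection{Deformations in rank one}

For a group with property (T), the $\pi_z$ cannot be unitary. For groups acting on products of hyperbolic spaces we build them from an $L^p$ norm of a twisted gradient. The main point is that this norm is independent of the base point up to a constant that stays bounded as $z \to 0$.

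For subgroups of $\SL_2(\mathbb{K})$ we use unitary representations. Here $\psi$ is a height function, and the main point is a count of the elements of bounded height.

\subsection{Related work}

Actions of hyperbolic groups on $L^p$ spaces go back to Bourdon and Pajot \cite{BP03} and Yu \cite{Yu05}. The four point estimate that we use is due to Mineyev and Yu \cite{MY02}, and we take it from Nica and \v{S}pakula \cite{NS16}. Uniformly bounded representations approaching the trivial one were constructed for rank one Lie groups by Cowling \cite{Cow83} (see also Dooley \cite{Doo04}), and for hyperbolic groups by Boucher and \v{S}pakula \cite{BS23}. Our twisted gradient is a close relative of the Sobolev norms in these papers; see also the recent work of Gartland and Zheng \cite{GZ26}. These results concern the infinite group, and do not give embeddings of its finite quotients.

For finite quotients, local information was known to give \emph{fibred} coarse embeddings \cite{CWW13}, and embeddings of expanders of large girth into CAT(0) cones \cite{Kon12}. Our treatment of $\SL_2(\mathbb{K})$ is a quantitative form of an argument of Guentner, Higson and Weinberger \cite{GHW05}, with a height in the style of Moriwaki \cite{Mor00}. Finally, a Banach space of finite cotype that is coarsely universal for separable metric spaces was recently constructed in \cite{Cot26}. No uniformly convex space can be universal in that sense, because super-expanders exist.

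\medskip
\noindent\textbf{Structure of this paper.}
Section \ref{prelim sec} contains preliminaries. In \S\ref{laplace sec} we construct the test function, and in \S\ref{local to global sec} we prove the local-to-global principle. Deformations are constructed in \S\ref{hyperbolic sec} for groups acting on hyperbolic spaces and in \S\ref{SL2 sec} for subgroups of $\SL_2$. The results stated above are deduced in \S\ref{super-expanders sec}.

\section{Preliminaries}
\label{prelim sec}

\subsection{Basic notation}

We write $A \lesssim B$ if $A \leq CB$ for a constant $C$ whose dependence is specified in each section. Throughout, $1 < q \leq 2 \leq p < \infty$ and $1/p + 1/q = 1$.

For a group $\Gamma$, $\R[\Gamma]$ is the space of finitely supported real functions on $\Gamma$, with the left translation action. We write $\delta_\gamma$ for the point masses, $\Vert \cdot \Vert_q$ for the $\ell^q$ norm, and $\langle \phi, \mu \rangle = \sum_\gamma \phi(\gamma) \mu(\gamma)$. For a finite signed measure $\sigma$ on $[0,\infty)$, $\Vert \sigma \Vert$ is its total variation and $\widehat{\sigma}(w) = \int e^{-wt} \, d\sigma(t)$ is its Laplace transform.

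\subsection{Marked groups}

A \emph{$k$-marked group} is a group with a generating $k$-tuple. We denote by $S$ the set of these generators and their inverses, by $d$ the left invariant word metric, and by $B(u,\rho)$ the closed balls. Two $k$-marked groups are \emph{$R$-close} if the same words of length at most $R$ are trivial in both. These relations define the usual compact topology on the space of $k$-marked groups.

Suppose that $G$ is $R$-close to $\Gamma$. Reading words from $u \in G$ identifies $B(u,R/4) \subseteq G$ isometrically with $B(e,R/4) \subseteq \Gamma$. On the intersection of two such balls, the two identifications differ by a left translation of $\Gamma$. Hence a left invariant seminorm $N$ on $\R[\Gamma]$ can be evaluated, without ambiguity, on every $\mu \in \R[G]$ that is supported in a ball of radius $R/4$. We denote the result by $N(\mu)$.

\subsection{A class of super-reflexive spaces}

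A \emph{tree of depth $n$} in a vector space is a sequence $x = (x_1,\dots,x_n)$ of vector valued functions of $\varepsilon \in \{\pm 1\}^n$, where $x_i$ depends only on $\varepsilon_1,\dots,\varepsilon_{i-1}$. So a tree consists of $2^n-1$ vectors. We put $\Sigma x = \sum_i \varepsilon_i x_i$ and denote by $\Avg$ the average over $\varepsilon$. Iterating the inequality $|s+t|^q + |s-t|^q \leq 2|s|^q + 2|t|^q$ shows that in every $L^q$ space
\begin{equation}
\label{clarkson}
\Avg \Vert \Sigma x \Vert_q^q \leq \sum_{i=1}^n \Avg \Vert x_i \Vert_q^q .
\end{equation}

\begin{definition}
$\mathcal{E}(q,n)$ is the class of Banach spaces in which every tree of depth $n$ satisfies
\[
\Avg \Vert \Sigma x \Vert^q \leq 3^{-q} n^{q-1} \sum_{i=1}^n \Avg \Vert x_i \Vert^q .
\]
\end{definition}

This class is clearly closed under $\ell^q$-sums. The next lemma is standard.

\begin{lemma}
\label{superreflexive lemma}
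Every space in $\mathcal{E}(q,n)$ has an equivalent uniformly convex norm.
\end{lemma}

\begin{proof}
The defining inequality passes to finitely representable spaces. By Enflo's theorem \cite{Enf72}, it therefore suffices to show that each $\B \in \mathcal{E}(q,n)$ is reflexive. If it is not, James's theorem \cite{Jam64} gives vectors $y_l$ and functionals $f_j$ of norm at most $1$, with $f_j(y_l) = 3/4$ for $j \leq l$ and $f_j(y_l) = 0$ for $j > l$.

Let $\varepsilon$ select $j \in \{1,\dots,2^n\}$ by repeated halving, where $\varepsilon_i = 1$ selects the left half of the current interval. Let $x_i = y_l$, where $l$ is the last index of that left half. Then $f_j(x_i)$ is $3/4$ if $\varepsilon_i = 1$ and $0$ otherwise. Thus $\Avg \Vert \Sigma x \Vert \geq 3n/8$, while the defining inequality gives $\Avg \Vert \Sigma x \Vert \leq n/3$.
\end{proof}

An \emph{$(r,R)$-map} on a marked group is a $1$-Lipschitz map $f$ to a Banach space such that $\Vert f(u) - f(v) \Vert \geq r$ whenever $d(u,v) \geq R$.

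\begin{lemma}
\label{assembly lemma}
Fix $q,n$ and a family of marked groups. Assume that for every $r$ there is $R$ such that each member of the family has an $(r,R)$-map to a space in $\mathcal{E}(q,n)$. Then the family embeds equi-coarsely into a uniformly convex Banach space.
\end{lemma}

\begin{proof}
For a member $G$, let $f_j$ be a $(4^j,R_j)$-map with $f_j(e) = 0$, where $R_j$ does not depend on $G$. The map $\bigoplus_{j \geq 1} 2^{-j} f_j$ to the $\ell^q$-sum of the targets is $1$-Lipschitz. It separates points at distance at least $R_j$ by at least $2^j$. Take the $\ell^q$-sum over all $G$ and apply Lemma \ref{superreflexive lemma}.
\end{proof}

\section{A rapidly decaying function controlled by exponentials}
\label{laplace sec}

\begin{lemma}
\label{laplace lemma}
For every $a > 2$ there are constants $\beta \in (0,1)$, $A, c > 0$ and a continuous function $F : [0,\infty) \to \R$ such that $F(0) = 1$, $|F(t)| \leq A e^{-ct^a}$, and every finite signed measure $\sigma$ on $[0,\infty)$ satisfies
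\[
\Big| \int F \, d\sigma \Big| \leq A \Big( \int_1^\infty |\widehat{\sigma}(w)| \, \frac{dw}{w^2} \Big)^{\beta} \Vert \sigma \Vert^{1-\beta} .
\]
\end{lemma}

\begin{proof}
Constants depend only on $a$. Let $b = a/(a-1) \in (1,2)$, and fix $\vartheta < \pi/2$ with $b\vartheta > \pi/2$. Let $\mathcal{C}$ be the contour formed by the two rays $1 + e^{\pm i\vartheta}[0,\infty)$, oriented upwards. On $\mathcal{C}$ we have $\Re w \geq 1$ and $\Re w^b \leq C_1 - c_1 |w|^b$ for some $C_1,c_1>0$. Define
\[
F(t) = \frac{b}{2\pi i} \int_{\mathcal{C}} e^{w^b - wt} \, \frac{dw}{w} .
\]
This function is continuous, and it is real by symmetry. For $t = 0$, the substitution $u = w^b$ turns it into $\frac{1}{2\pi i} \int e^u \, du/u$. The new contour passes to the right of $0$ and goes to infinity in the directions $\pm b\vartheta$, which lie in the open left half plane. So $F(0) = 1$.

For $w_0 \geq 1$ we may move the contour to $w_0 \mathcal{C}$, which gives $|F(t)| \lesssim \exp(C_1 w_0^b - w_0 t)$. For large $t$, the choice $w_0 = (t/2C_1)^{a-1}$ yields the stated decay.

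Next put $g(w) = \widehat{\sigma}(w)/w^2$ and $I(\theta) = \int_0^\infty |g(1 + re^{i\theta})| \, dr$ for $0 \leq \theta \leq \pi/2$. Since $|\widehat{\sigma}| \leq \Vert \sigma \Vert$ in the right half plane, $I(\theta) \leq \frac{\pi}{2} \Vert \sigma \Vert$. For a measurable function $\chi$ with $|\chi| \leq 1$, the function
\[
\zeta \mapsto \int_0^\infty \chi(r) \, e^{i\zeta} g(1 + re^{i\zeta}) \, dr
\]
is continuous on the strip $0 \leq \Re \zeta \leq \pi/2$ and holomorphic inside it. By a change of variable, it is bounded by $I(\Re \zeta)$. Applying the three lines theorem and taking the supremum over $\chi$, we get
\[
I(\vartheta) \lesssim I(0)^\beta \Vert \sigma \Vert^{1-\beta}, \qquad \beta = 1 - 2\vartheta/\pi .
\]
Finally, $\int F \, d\sigma = \frac{b}{2\pi i} \int_{\mathcal{C}} g(w) \, w e^{w^b} \, dw$, and $w e^{w^b}$ is bounded on $\mathcal{C}$. As $\sigma$ is real, $|g|$ has the same integral on the two rays. Hence $|\int F \, d\sigma| \lesssim I(\vartheta)$.
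\end{proof}

\section{The local-to-global principle}
\label{local to global sec}

Let $\Gamma$ be a marked group and $K \geq 1$.

\begin{definition}
A left invariant seminorm $N$ on $\R[\Gamma]$ is \emph{$(q,K)$-admissible} if $N(\delta_e) \leq K$ and the following hold.
\begin{enumerate}[label=(N\arabic*)]
\item Every tree $x$, of any depth, satisfies $\Avg N(\Sigma x)^q \leq K^q \sum_i \Avg N(x_i)^q$.
\item For all $\rho, M \in \mathbb{N}$ and $\eta > 0$ there is $D$ with the following property. If at most $M$ functions $\mu_l$ are supported in balls of radius $\rho$ whose centers are at pairwise distance more than $D$, then
\[
N\Big( \sum_l \mu_l \Big) \leq K \Big( \sum_l N(\mu_l)^q \Big)^{1/q} + \eta \sum_l \Vert \mu_l \Vert_1 .
\]
\end{enumerate}
\end{definition}

By Minkowski's inequality, if $N_1,\dots,N_m$ are $(q,K)$-admissible then so is $(\sum_l c_l N_l^q)^{1/q}$ for every probability vector $(c_l)$.

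\begin{definition}
\label{deformation def}
Let $a > 2$. A \emph{deformation of type $(q,K,a)$} of $\Gamma$ consists of $(q,K)$-admissible seminorms $N_z$, $z > 0$, and probability measures $\nu_\gamma$, $\gamma \in \Gamma$, on $[0,\infty)$, such that:
\begin{enumerate}[label=(D\arabic*)]
\item $\big| \sum_\gamma \mu(\gamma) \widehat{\nu}_\gamma(z) \big| \leq N_z(\mu)$ for all $z>0$ and $\mu \in \R[\Gamma]$.
\item $N_z(\delta_e - \delta_s) \to 0$ as $z \to 0$, for every $s \in S$.
\item $\sum_\gamma \int e^{-ct^a} \, d\nu_\gamma(t) < \infty$ for every $c > 0$.
\end{enumerate}
\end{definition}

\begin{theorem}
\label{local to global thm}
For all $q,K,a$ there is $n$ such that the following holds. If $\Gamma$ has a deformation of type $(q,K,a)$, then for every $r$ there is $R$ such that every marked group $G$ that is $R$-close to $\Gamma$ has an $(r,R)$-map to a space in $\mathcal{E}(q,n)$.
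\end{theorem}

The rest of this section is the proof. Let $F,\beta,A$ be given by Lemma \ref{laplace lemma}. Choose $n$ so large that $\Theta = n^{q-1}$ satisfies $\Theta^{\beta/2} \geq 27K^4$, and put $\lambda = \Theta^{1-\beta/2}$. Then
\begin{equation}
\label{constants}
3K^{2q} \lambda \leq 3^{-q} \Theta, \qquad \sum_{j \geq 0} \Theta^{-\beta j/2q} \leq 2, \qquad \sum_{j \geq 0} \lambda^{-j/q} \leq 2 .
\end{equation}
Fix $\tau \in (0,1)$. At the end it will be taken small in terms of $r$.

\subsection{A seminorm and a test function on $\Gamma$}

Choose $W \geq 1$ with $(2K)^q / W \leq \tau/2$. By (D2) and dominated convergence, we can choose $z > 0$ so that $N_{z'}(\delta_e - \delta_s)^q \leq \tau/2$ for all $z' \leq Wz$ and $s \in S$, and so that the function
\[
\phi(\gamma) = \int F(zt) \, d\nu_\gamma(t)
\]
has $\phi(e) \geq 1/2$. By (D3), $\phi \in \ell^1(\Gamma)$. Choose $J \geq 1$ and define $\eta$ by
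\begin{equation}
\label{J def}
\lambda^J \tau \geq \Vert \phi \Vert_1^q, \qquad \eta^q = \tau \Theta^{-J} .
\end{equation}
Choose $\ell \in \mathbb{N}$ such that $|\phi| \leq \eta/2$ outside $B(e,\ell)$. Let $\phi_0$ be equal to $\phi$ on that ball and to $0$ elsewhere.

\begin{claim}
\label{N claim}
There is a $(q,K)$-admissible seminorm $N$ such that $N(\delta_e - \delta_s)^q \leq \tau$ for all $s \in S$, and
\begin{equation}
\label{test ineq}
|\langle \phi_0, \mu \rangle| \leq A \, N(\mu)^\beta \Vert \mu \Vert_1^{1-\beta} + \eta \Vert \mu \Vert_1 \qquad \text{for all } \mu \in \R[\Gamma].
\end{equation}
\end{claim}

\begin{proof}
If $\Vert \sigma \Vert \leq 1$, then $\widehat{\sigma}$ is $1$-Lipschitz and bounded by $1$ on $[1,\infty)$. Hence there is a step function $w \mapsto w' \in [1,w]$, with finitely many values, such that for all these $\sigma$
\[
A \Big( \int_1^\infty |\widehat{\sigma}(w) - \widehat{\sigma}(w')| \, \frac{dw}{w^2} \Big)^\beta \leq \frac{\eta}{2} .
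\]
Define $N(\mu)^q = \int_1^\infty N_{w'z}(\mu)^q \, dw/w^2$. Since $dw/w^2$ is a probability measure, $N$ is admissible. Splitting the integral at $W$ gives $N(\delta_e - \delta_s)^q \leq \tau$.

Let $\Vert \mu \Vert_1 = 1$, and let $\sigma$ be the image of $\sum_\gamma \mu(\gamma) \nu_\gamma$ under $t \mapsto zt$. Then $\int F \, d\sigma = \langle \phi, \mu \rangle$. By (D1) and H\"older's inequality, $\int_1^\infty |\widehat{\sigma}(w')| \, dw/w^2 \leq N(\mu)$. Lemma \ref{laplace lemma} now gives $|\langle \phi, \mu \rangle| \leq A N(\mu)^\beta + \eta/2$. Replacing $\phi$ by $\phi_0$ costs at most $\eta/2$.
\end{proof}

\subsection{Systems of clusters}

Choose a non-decreasing function $\sep : \mathbb{N} \to \mathbb{N}$ with $\sep(\rho) \geq 2\rho + 2\ell$, such that (N2) holds for $N$ with the parameters $\rho$, $M = 2^{nJ}$, $\eta$ and $D = \sep(\rho)$. Put $\rho_0 = 1$. Let $\rho_{j+1}$ be the result of applying the map $\rho \mapsto \rho + \sep(\rho)$ to $\rho_j$ exactly $2^{n(j+1)}$ times. Set $R = 4(\ell + 2\rho_J)$, and let $G$ be $R$-close to $\Gamma$.

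For $0 \leq j < J$, a \emph{system of level $j$} is a pair $(Z,\rho)$. Here $\rho \leq \rho_j$ is a positive integer, and $Z \subseteq G$ is a set of at most $2^{nj}$ points at pairwise distance more than $\sep(\rho)$. The \emph{balls} of the system are the disjoint sets $B(u,\rho)$, $u \in Z$. The system \emph{carries} $\mu \in \R[G]$ if its balls cover the support of $\mu$. In that case we let $\mu^u$ be the restriction of $\mu$ to $B(u,\rho)$, and put
\[
N_{Z,\rho}(\mu)^q = \sum_{u \in Z} N(\mu^u)^q .
\]

\begin{claim}
\label{merge claim}
Let $j + 1 < J$. Given at most $2^n$ systems of level $j$, there is a system $(Z',\rho')$ of level $j+1$ with the following property. If $\mu$ is carried by one of the given systems $(Z,\rho)$, then it is carried by $(Z',\rho')$, and
\[
N_{Z',\rho'}(\mu)^q \leq 2K^q N_{Z,\rho}(\mu)^q + 2\eta^q \Vert \mu \Vert_1^q .
\]
\end{claim}

\begin{proof}
Start with the union of all the sets of centers and with $\rho' = \rho_j$. As long as two centers are within distance $\sep(\rho')$, delete one of them and replace $\rho'$ by $\rho' + \sep(\rho')$. This stops after at most $2^{n(j+1)}$ steps, at a system of level $j+1$. Every ball of every given system lies in exactly one of the new balls.

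The restriction of $\mu$ to a new ball is therefore the sum of some of the $\mu^u$, $u \in Z$. Identify the new ball isometrically with a ball of $\Gamma$ and apply (N2) to this sum. Raise the result to the power $q$, using $(s+t)^q \leq 2s^q + 2t^q$, and sum over the new balls.
\end{proof}

\subsection{The norm on $\R[G]$}

For $\mu \in \R[G]$ define
\[
\Phi_j(\mu) =
\begin{cases}
\lambda^j \Big( \inf N_{Z,\rho}(\mu)^q + \tau \Theta^{-j} \Vert \mu \Vert_1^q + \tau \Vert \mu \Vert_q^q \Big) & 0 \leq j < J, \\[1mm]
\lambda^j \, \tau \Vert \mu \Vert_q^q & j \geq J .
\end{cases}
\]
The infimum is over the systems of level $j$ that carry $\mu$, and it is $\infty$ if there are none.

\begin{claim}
\label{shift claim}
For every $j \geq 0$ and every tree $x$ of depth $n$ in $\R[G]$,
\[
\Avg \Phi_{j+1}(\Sigma x) \leq 3^{-q} \Theta \sum_i \Avg \Phi_j(x_i) .
\]
\end{claim}

\begin{proof}
If $j + 1 \geq J$, this follows from \eqref{clarkson} and \eqref{constants}. Let $j + 1 < J$, and assume that the right hand side is finite. For each of the $2^n - 1$ vectors of the tree, choose a system of level $j$ that carries it. Denote the corresponding values of $N_{Z,\rho}$ by $N_*(x_i)$, and let $(Z',\rho')$ be given by Claim \ref{merge claim}. This system carries all values of $\Sigma x$. Applying (N1) in each of its balls, we get
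\begin{align*}
\Avg N_{Z',\rho'}(\Sigma x)^q &\leq K^q \sum_i \Avg N_{Z',\rho'}(x_i)^q \\
&\leq \sum_i \Avg \big( 2K^{2q} N_*(x_i)^q + 2K^q \eta^q \Vert x_i \Vert_1^q \big) .
\end{align*}
Here $\eta^q \leq \tau \Theta^{-j}$ by \eqref{J def}. By the triangle and H\"older inequalities,
\[
\tau \Theta^{-j-1} \Avg \Vert \Sigma x \Vert_1^q \leq \tau \Theta^{-j} \sum_i \Avg \Vert x_i \Vert_1^q .
\]
The $\ell^q$ term is bounded by \eqref{clarkson}. Adding the three estimates and optimizing over the chosen systems gives the claim with the constant $3K^{2q}\lambda$. By \eqref{constants} this is at most $3^{-q}\Theta$.
\end{proof}

Let $\Phi(\mu)$ be the infimum of $\sum_j \Phi_j(\mu_j)$ over all finite decompositions $\mu = \sum_j \mu_j$. It is finite, even and homogeneous of degree $q$. Given a tree $x$, decompose each of its vectors in this way. This writes $x$ as a sum of trees $x^{(j)}$, and we may place $\Sigma x^{(j)}$ at level $j+1$. Claim \ref{shift claim} then yields
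\begin{equation}
\label{Phi tree}
\Avg \Phi(\Sigma x) \leq 3^{-q} n^{q-1} \sum_i \Avg \Phi(x_i) .
\end{equation}

The function $\Phi$ need not be convex, so we pass to its convex envelope:
\[
\Vert \mu \Vert^q = \inf \Big\{ \sum_l c_l \Phi(\mu_l) : \mu = \sum_l c_l \mu_l \text{ is a finite convex combination} \Big\} .
\]
The envelope is convex, even and homogeneous of degree $q$, so $\Vert \cdot \Vert$ is a seminorm. It inherits \eqref{Phi tree}. Indeed, write each vector of a tree as the mean of a finitely valued random vector, apply \eqref{Phi tree} to the resulting random tree, and take expectations. So the Banach space $\B$ obtained from $(\R[G], \Vert \cdot \Vert)$ by separation and completion belongs to $\mathcal{E}(q,n)$.

\subsection{Distances between point masses}

For $u \in G$ and $s \in S$, the function $\delta_u - \delta_{us}$ is carried by the system $(\{u\},1)$ of level $0$. Claim \ref{N claim} gives
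\begin{equation}
\label{upper bound}
\Vert \delta_u - \delta_{us} \Vert^q \leq \Phi_0(\delta_u - \delta_{us}) \leq \tau + 4\tau + 2\tau = 7\tau .
\end{equation}

For the lower bound, let $\phi_u$ be the copy of $\phi_0$ on $B(u,\ell) \subseteq G$, extended by zero. We claim that $|\langle \phi_u, \mu \rangle| \leq c_j \Phi_j(\mu)^{1/q}$ for all $\mu$, where
\[
c_j =
\begin{cases}
A \tau^{-(1-\beta)/q} \Theta^{-\beta j/2q} + \lambda^{-j/q} & j < J, \\
\lambda^{-(j-J)/q} & j \geq J .
\end{cases}
\]
For $j \geq J$ this follows from $|\langle \phi_u, \mu \rangle| \leq \Vert \phi \Vert_1 \Vert \mu \Vert_q$ and \eqref{J def}.

For $j < J$, let $(Z,\rho)$ be a system of level $j$ carrying $\mu$. Since $\sep(\rho) \geq 2\rho + 2\ell$, at most one of its balls meets $B(u,\ell)$. That ball lies in $B(u,R/4)$, so \eqref{test ineq} applies and gives
\[
|\langle \phi_u, \mu \rangle| \leq A \, N_{Z,\rho}(\mu)^\beta \Vert \mu \Vert_1^{1-\beta} + \eta \Vert \mu \Vert_1 .
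\]
Now take the infimum over $(Z,\rho)$. Both $\inf N_{Z,\rho}(\mu)^q$ and $\tau\Theta^{-j} \Vert \mu \Vert_1^q$ are at most $\lambda^{-j} \Phi_j(\mu)$. Since $\eta^q \leq \tau\Theta^{-j}$ and $\Theta^{1-\beta}/\lambda = \Theta^{-\beta/2}$, we obtain the stated $c_j$.

By \eqref{constants}, $\sum_j c_j \leq (2A+4) \tau^{-(1-\beta)/q}$. Hence
\[
|\langle \phi_u, \mu \rangle|^q \leq (2A+4)^q \tau^{-(1-\beta)} \Phi(\mu) .
\]
The left hand side is convex in $\mu$, so $\Phi(\mu)$ may be replaced by $\Vert \mu \Vert^q$. If $d(u,v) \geq R$, then $\langle \phi_u, \delta_u - \delta_v \rangle = \phi(e) \geq 1/2$, and therefore
\begin{equation}
\label{lower bound}
\Vert \delta_u - \delta_v \Vert \geq \frac{\tau^{(1-\beta)/q}}{4A+8} .
\end{equation}

By \eqref{upper bound}, the map $u \mapsto (7\tau)^{-1/q} \delta_u \in \B$ is $1$-Lipschitz. By \eqref{lower bound}, it separates points at distance at least $R$ by at least $\tau^{-\beta/q} / (28A+56)$. This exceeds $r$ when $\tau$ is small enough, and Theorem \ref{local to global thm} follows. \qed

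\section{Deformations of groups acting on hyperbolic spaces}
\label{hyperbolic sec}

\subsection{Rank one spaces}

\begin{definition}
A \emph{rank one space} is a proper metric space $X$ with a Borel measure $m$, for which there are constants $L \geq 1$, $\alpha \in (0,1]$ and $h, C > 0$ such that:
\begin{enumerate}[label=(H\arabic*)]
\item Any two points are the endpoints of a \emph{chain}, that is, a sequence $x_0,\dots,x_n$ with $\big| d(x_i,x_l) - |i-l| \big| \leq L$ for all $i,l$.
\item For every $L'$ there is $C'$ such that, whenever $d(x,x') \leq L'$ and $d(y,y') \leq L'$,
\[
|d(x,y) - d(x,y') - d(x',y) + d(x',y')| \leq C' e^{-\alpha d(x,y)} .
\]
\item $m(B(x,L)) \geq 1/C$ and $m(B(x,r)) \leq Ce^{hr}$ for all $x$ and $r$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{examples lemma}
The following are rank one spaces:
\begin{enumerate}
\item a rank one symmetric space of non-compact type, with its Riemannian volume;
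\item the vertex set of a tree of bounded degree, with the counting measure;
\item a non-elementary hyperbolic group, with the counting measure and the Green metric of a finitely supported symmetric generating random walk.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first two cases (H1) and (H3) are clear. The Green metric is left invariant, quasi-isometric to the word metric, and additive along word geodesics up to a bounded error \cite{BHM11}. This gives (H1) and (H3) in the third case.

Nica and \v{S}pakula \cite{NS16} proved that CAT($-1$) spaces and Green metrics are strongly hyperbolic. This means that for some $\alpha > 0$, which may be decreased at will, the Gromov products satisfy
\[
e^{-\alpha (x' | y)_x} \leq e^{-\alpha (x' | y')_x} + e^{-\alpha (y' | y)_x} \qquad \text{for all } x,x',y,y' .
\]
The expression in (H2) equals $2|(x'|y)_x - (x'|y')_x|$. Both of these products lie in $[0,L']$, and $(y'|y)_x \geq d(x,y) - L'$. So (H2) follows from the last inequality, its counterpart with $y$ and $y'$ exchanged, and the mean value theorem.
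\end{proof}

\subsection{The twisted gradient}

Let $X$ be a rank one space, and fix $p > 2 + 4h/\alpha$. In this section the constants in $\lesssim$ may depend on the spaces and on $p$. They never depend on the parameters $z,\kappa,o,o'$ or on the function $\phi$.

Let $Y$ be the disjoint union of $X$ and $\{(c,c') \in X^2 : d(c,c') \leq 4L\}$, with the measures $m$ and $m \otimes m$. For $y = c$ or $y = (c,c')$ we put $\bar{y} = c$. For $0 < z \leq \alpha/4$, a base point $o \in X$ and a bounded Borel function $\phi$ on $X$, define $D_o \phi : Y \to \R$ by
\[
D_o \phi(c) = 1_{B(o,L)}(c) \phi(c), \qquad
D_o \phi(c,c') = z^{-1/q} \Big( \phi(c) - e^{z(d(o,c') - d(o,c))} \phi(c') \Big) .
\]
The second expression vanishes for $\phi = e^{-z d(o,\cdot)}$.

\begin{lemma}
\label{base point lemma}
For all $0 < z \leq \alpha/4$, $0 \leq \kappa \leq z$ and $o,o' \in X$,
\begin{equation}
\label{base point ineq}
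\int_Y e^{-\kappa d(o',\bar{y})} |D_{o'} \phi(y)|^p \, dy \lesssim \int_Y e^{-\kappa d(o',\bar{y})} |D_o \phi(y)|^p \, dy .
\end{equation}
\end{lemma}

\begin{proof}
Denote the right hand side by $I$. Let $a(x)$ be the $L^p$ norm of $\phi$ on $B(x,L)$. Let $g(x,r)$ be the $L^p$ norm of $z^{1/q} D_o \phi$ on the pairs $(c,c')$ with $c \in B(x,r)$, and put $g(x) = g(x,L)$.

\emph{Step 1: propagation along chains.}
Put $f = e^{z d(o,\cdot)} \phi$, and let $\bar{f}(x)$ be the mean of $f$ on $B(x,L)$. Then
\[
f(c) - f(c') = e^{z d(o,c)} z^{1/q} D_o \phi(c,c') .
\]
If $d(x,x') \leq 2L$, all pairs in $B(x,L) \times B(x',L)$ belong to $Y$. So by (H3), both $|\bar{f}(x) - \bar{f}(x')|$ and the $L^p$ norm of $f - \bar{f}(x)$ on $B(x,L)$ are $\lesssim e^{z d(o,x)} g(x)$. Consecutive points of a chain are within distance $2L$. Telescoping the means, we find that every chain $y_0,\dots,y_s$ satisfies
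\begin{equation}
\label{propagation}
e^{z d(o,y_s)} a(y_s) \lesssim e^{z d(o,y_0)} a(y_0) + \sum_{l=0}^{s} e^{z d(o,y_l)} g(y_l),
\end{equation}
with a constant independent of $s$.

\emph{Step 2: a Hardy inequality.}
Fix a chain $o = x_0,\dots,x_n = o'$, and put $w_i = e^{-\kappa(n-i)/p}$. For $r \geq 1$, a point $c$ lies in $B(x_i,r)$ for $\lesssim r$ indices $i$. For these indices $w_i^p \lesssim e^{\kappa r} e^{-\kappa d(o',c)}$. Since $p/q = p-1$, it follows that
\begin{equation}
\label{overlap}
w_0^p a(o)^p \lesssim I, \qquad \sum_i w_i^p g(x_i,r)^p \lesssim r e^{\kappa r} z^{p-1} I .
\end{equation}
Apply \eqref{propagation} to $x_0,\dots,x_i$. As $\kappa/p \leq z/2$, we have $w_i \leq e^{z(i-l)/2} w_l$ for $l \leq i$. Thus
\[
w_i a(x_i) \lesssim e^{-zi/2} w_0 a(o) + \sum_{l \leq i} e^{-z(i-l)/2} w_l g(x_l) .
\]
The sequence $(e^{-zi/2})_{i \geq 0}$ has $\ell^s$ norm $\lesssim z^{-1/s}$ for $s = 1,q,p$. So H\"older's inequality and Young's convolution inequality, together with \eqref{overlap} for $r = L$, give respectively
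\begin{equation}
\label{hardy}
a(o')^p \lesssim I, \qquad z \sum_i w_i^p a(x_i)^p \lesssim I .
\end{equation}
The first bound takes care of the part of the left hand side of \eqref{base point ineq} that comes from $X \subseteq Y$.

\emph{Step 3: changing the base point.}
Summing (H2) along the chain, we obtain for $(c,c') \in Y$
\[
|D_{o'} \phi(c,c') - D_o \phi(c,c')| \lesssim z^{1/p} |\phi(c')| \sum_i e^{-\alpha d(x_i,c')} .
\]
If $x_{i_0}$ is a point of the chain closest to $c'$, then $2d(x_i,c') \geq |i - i_0| - L$. Hence $\sum_i e^{-\alpha d(x_i,c')/2} \lesssim 1$. By H\"older's inequality,
\[
\Big( \sum_i e^{-\alpha d(x_i,c')} \Big)^p \lesssim \sum_i e^{-\alpha p \, d(x_i,c')/2} .
\]
Integrate over $c$ and group the points $c'$ by their distance to $x_i$. It remains to show that
\[
T = z \sum_{r=1}^\infty e^{(\kappa - \alpha p/2) r} \sum_i w_i^p \int_{B(x_i,r)} |\phi|^p \, dm \lesssim I .
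\]

For $x \in B(x_i, r+L)$, apply \eqref{propagation} to a chain from $x_i$ to $x$. It gives
\[
a(x) \lesssim e^{zr} \big( a(x_i) + r \, g(x_i,r+4L) \big).
\]
By Fubini's theorem and (H3),
\[
\int_{B(x_i,r)} |\phi|^p \, dm \lesssim \int_{B(x_i,r+L)} a^p \, dm \lesssim e^{(h+pz)r} \big( a(x_i)^p + r^p g(x_i,r+4L)^p \big) .
\]
Using \eqref{overlap} and \eqref{hardy}, we conclude that
\[
T \lesssim I \sum_{r=1}^\infty r^{p+1} e^{(2\kappa + h + pz - \alpha p/2) r} .
\]
The coefficient of $r$ in the exponent is at most $\alpha/2 + h - \alpha p/4 < 0$. So $T \lesssim I$.
\end{proof}

\subsection{The deformation}

\begin{proposition}
\label{hyperbolic deformation prop}
Let a marked group $\Gamma$ act by measure preserving isometries on each of finitely many rank one spaces, so that the diagonal action on their product is proper. Then $\Gamma$ has a deformation of type $(q,K,3)$ for some $q$ and $K$.
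\end{proposition}

\begin{proof}
Choose $L,\alpha,h$ that work for all the factors. Let $X$ now denote their product, with the sum metric and the product measure. For $x \in X$, let $U_x$ be the product of the balls of radius $L$ around the coordinates of $x$. Fix $x_0 \in X$. By properness, the sets $U_{\gamma x_0}$ overlap boundedly. Hence, after increasing $h$,
\begin{equation}
\label{orbit growth}
|\{\gamma : d(x_0,\gamma x_0) \leq r\}| \lesssim e^{hr} .
\end{equation}
In this proof, constants may also depend on the action. Fix $p > 2 + 4h/\alpha$. Let $\nu_\gamma$ be the distribution of $d(x_0,x)$ for $x$ uniformly distributed in $U_{\gamma x_0}$. Then (D3) follows from \eqref{orbit growth}. It suffices to prove (D1) up to a constant, since all the $N_z$ can be multiplied by this constant.

For $z > \alpha/4$ we take $N_z = \Vert \cdot \Vert_q$, which is admissible by \eqref{clarkson}. Here $\widehat{\nu}_\gamma(z) \lesssim e^{-\alpha d(x_0,\gamma x_0)/4}$, and the right hand side is in $\ell^p(\Gamma)$ by \eqref{orbit growth}. This gives (D1).

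Now let $z \leq \alpha/4$. Let $Y$ be the product of the spaces $Y$ attached to the factors, with $\bar{y}$ defined coordinatewise. For $o \in X$, let $D_o$ be the tensor product of the operators attached to the coordinates of $o$. Applying Lemma \ref{base point lemma} in one variable at a time shows that \eqref{base point ineq} holds in this setting too.

For a bounded Borel function $\phi$ on $X$, let $\bar{\phi}(x)$ be its mean on $U_x$. Put $\mu(\phi) = \sum_\gamma \mu(\gamma) \bar{\phi}(\gamma x_0)$, and define
\[
N_{z,o}(\mu) = \sup \{ |\mu(\phi)| : \Vert D_o \phi \Vert_p \leq 1 \}, \qquad N_z = \sup_{o \in X} N_{z,o} .
\]
The seminorm $N_z$ is left invariant. By \eqref{base point ineq} with $\kappa = 0$, we have $N_z \lesssim N_{z,o}$ for every $o$. On $X \subseteq Y$ the function $D_x \phi$ equals $1_{U_x} \phi$, so $N_z(\delta_e) \lesssim 1$. It remains to check four conditions.

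\emph{(D1).} Use the function $\phi = e^{-z d(x_0,\cdot)}$. It satisfies $\Vert D_{x_0} \phi \Vert_p \lesssim 1$ and $\bar{\phi}(\gamma x_0) = \widehat{\nu}_\gamma(z)$.

\emph{(D2).} Suppose that $x$ and $x'$ differ in one coordinate only, by at most $2L$. Then $\bar{\phi}(x) - \bar{\phi}(x')$ is the mean of $\phi(c) - \phi(c')$ over pairs $c \in U_x$, $c' \in U_{x'}$ that differ only in this coordinate. Each such difference is $z^{1/q}$ times a value of $D_x \phi$, plus $O(z) \phi(c')$. Therefore
\[
|\bar{\phi}(x) - \bar{\phi}(x')| \lesssim z^{1/q} \Vert D_x \phi \Vert_p + z \Vert D_{x'} \phi \Vert_p \lesssim z^{1/q} \Vert D_{x_0} \phi \Vert_p .
\]
By (H1), finitely many such steps lead from $x_0$ to $s x_0$. So $N_z(\delta_e - \delta_s) \lesssim z^{1/q}$ for $s \in S$.

\emph{(N1).} By the Hahn--Banach theorem, $N_{z,o}(\mu)$ is the least norm of a function $v \in L^q(Y)$ that \emph{represents} $\mu$, in the sense that $\mu(\phi) = \int_Y v \, D_o \phi$ whenever $D_o\phi \in L^p$. Represent each vector of a tree optimally and apply \eqref{clarkson}. This gives (N1) for $N_{z,o}$ with constant $1$, and hence for $N_z$ with a constant independent of $z$.

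\emph{(N2).} Fix $z,\rho,M$ and $\eta' > 0$. The functions $\mu$ supported in $B(e,\rho)$ with $\Vert \mu \Vert_1 = 1$ form a compact set. Take a finite $\eta'$-net in it and represent its elements optimally, with base point $x_0$. Choose $t$ so that each representing function has norm at most $\eta'$ outside $\{y : d(x_0,\bar{y}) \leq t\}$. Put $\kappa = \min(z,1/t)$. Then for all $\mu$ supported in $B(e,\rho)$,
\[
|\mu(\phi)| \lesssim N_z(\mu) \Big( \int_Y e^{-\kappa d(x_0,\bar{y})} |D_{x_0} \phi|^p \Big)^{1/p} + \eta' \Vert \mu \Vert_1 \Vert D_{x_0} \phi \Vert_p ,
\]
with a constant independent of $\rho$, $t$ and $\eta'$.

Let $\mu_l$ be supported in $B(\gamma_l,\rho)$. Translate the last inequality by $\gamma_l$, and use \eqref{base point ineq} to move the base point from $\gamma_l x_0$ back to $x_0$. For $\Vert D_{x_0} \phi \Vert_p \leq 1$ we get
\[
|\mu_l(\phi)| \lesssim N_z(\mu_l) \Big( \int_Y e^{-\kappa d(\gamma_l x_0,\bar{y})} |D_{x_0} \phi|^p \Big)^{1/p} + \eta' \Vert \mu_l \Vert_1 .
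\]
If there are at most $M$ centers $\gamma_l$ and they are far enough apart, properness gives $\sum_l e^{-\kappa d(\gamma_l x_0,\cdot)} \leq 2$ everywhere. Summing over $l$ and applying H\"older's inequality,
\[
N_z\Big( \sum_l \mu_l \Big) \lesssim \Big( \sum_l N_z(\mu_l)^q \Big)^{1/q} + \eta' \sum_l \Vert \mu_l \Vert_1 .
\]
Since $\eta'$ is arbitrary, this is (N2).
\end{proof}

\section{Deformations of subgroups of $\SL_2$}
\label{SL2 sec}

By Schoenberg's theorem, a symmetric function $\psi : \Gamma \to [0,\infty)$ with $\psi(e) = 0$ is conditionally negative definite if and only if $e^{-z\psi}$ is positive definite for all $z > 0$.

\begin{proposition}
\label{hilbert deformation prop}
Let $\psi$ be a conditionally negative definite function on a marked group $\Gamma$. Assume that $|\{\gamma : \psi(\gamma) \leq r\}| \leq \exp(Cr^b)$ for some $C,b$ and all $r \geq 1$. Then $\Gamma$ has a deformation of type $(2,1,a)$ for every $a > \max(b,2)$.
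\end{proposition}

\begin{proof}
Let $\nu_\gamma$ be the point mass at $\psi(\gamma)$, and put
\[
N_z(\mu)^2 = \sum_{\gamma,\gamma'} \mu(\gamma) \mu(\gamma') e^{-z\psi(\gamma^{-1}\gamma')} .
\]
This is a Hilbert seminorm, so (N1) holds with equality. Since $e^{-z\psi}$ vanishes at infinity, the inner product of two functions with distant supports is arbitrarily small compared to the product of their $\ell^1$ norms. This gives (N2). Condition (D1) is the Cauchy--Schwarz inequality for $\mu$ and $\delta_e$. Condition (D2) is clear, and (D3) follows from the growth assumption.
\end{proof}

\begin{proposition}
\label{height prop}
Let $\mathbb{K}$ be a field, and let $\Gamma$ be a subgroup of $\SL_2(\mathbb{K})$ or $\PSL_2(\mathbb{K})$ generated by $k$ elements. Then $\Gamma$ has a function $\psi$ as in Proposition \ref{hilbert deformation prop}, with $b = 4k+1$.
\end{proposition}

\begin{proof}
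The function constructed below satisfies $\psi(-g) = \psi(g)$. So after lifting the generators we may assume that $\Gamma < \SL_2(\mathbb{K})$. Constants may depend on $\Gamma$.

Let $\mathcal{A}$ be the ring generated by the entries of the generators. It contains the entries of all elements of $\Gamma$, and we may assume that $\mathbb{K}$ is its field of fractions. Choose a transcendence basis $t_1,\dots,t_m$ of $\mathbb{K}$ over the prime field, so that $m \leq 4k$. Let $\mathcal{A}_0$ be the subring generated by the $t_i$. It is a polynomial ring over $\mathbb{Z}$ or over a finite prime field, and $\mathbb{K}$ has finite degree $D$ over its field of fractions $\mathbb{K}_0$. Choose $0 \neq f \in \mathcal{A}_0$ such that $\mathcal{A}$ is integral over $\mathcal{A}_0[1/f]$.

Consider on $\mathbb{K}_0$ the orders of vanishing at the irreducible factors of $f$ and, if $m \geq 1$, the valuation $-\deg$. Let $\mathcal{V}$ be the finite set of their extensions to $\mathbb{K}$, which are discrete valuations. For $v \in \mathcal{V}$, let $\Vert g \Vert_v$ be the maximum of $e^{-v(c)}$ over the entries $c$ of $g$.

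In characteristic $0$, almost every $\theta$ in the torus $\mathbb{T}^m \subseteq \mathbb{C}^m$ has algebraically independent coordinates. For such $\theta$, let $\Omega(\theta)$ be the set of the $D$ embeddings $\mathbb{K} \to \mathbb{C}$ sending each $t_i$ to $\theta_i$. Using the operator norm on $\SL_2(\mathbb{C})$ and the Haar probability measure on $\mathbb{T}^m$, put
\[
\psi(g) = \sum_{v \in \mathcal{V}} \log \Vert g \Vert_v + \int_{\mathbb{T}^m} \sum_{\iota \in \Omega(\theta)} \log \Vert \iota(g) \Vert \, d\theta .
\]
In positive characteristic the integral is omitted.

The integrand is measurable. Indeed, off a hypersurface it is a continuous symmetric function of the roots of the minimal polynomial of a primitive element of $\mathbb{K}/\mathbb{K}_0$, specialized at $\theta$. It is also integrable. For an entry $c$ of $g$, the number $|\iota(c)|$ is at most $1$ plus the largest absolute value at $\theta$ of a coefficient of the minimal polynomial of $c$, and $\log^+$ of the absolute value of a rational function is integrable on $\mathbb{T}^m$.

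Each $\log \Vert g \Vert_v$ is a multiple of the displacement of a vertex in the Bruhat--Tits tree of $v$. Each $\log \Vert \iota(g) \Vert$ is half the displacement of a point in hyperbolic $3$-space. The metrics of trees and of real hyperbolic spaces are conditionally negative definite (see \cite{BHV08,FH74}). Hence so is $\psi$.

Suppose that $\psi(g) \leq r$, where $r \geq 1$. Let $c$ be an entry of $g$, and let $y$ be a coefficient of the minimal polynomial of $c$ over $\mathbb{K}_0$. Since $\mathcal{A}_0[1/f]$ is integrally closed, it contains $y$. Up to sign, $y$ is an elementary symmetric function of at most $D$ conjugates of $c$. Therefore $y$ has valuation at least $-Dr$ for each of the chosen valuations of $\mathbb{K}_0$. In characteristic $0$ we also have $\int \log^+ |y| \, d\theta \lesssim r$.

It follows that $P = f^{\lceil Dr \rceil} y$ belongs to $\mathcal{A}_0$ and has degree $\lesssim r$. In characteristic $0$ it satisfies $\int \log |P| \, d\theta \lesssim r$. By Mahler's inequality \cite{Mah62}, every coefficient of $P$ is at most $2^{m \deg P} \exp \int \log |P| \, d\theta = e^{O(r)}$ in absolute value. In either characteristic there are thus $\exp(O(r^{m+1}))$ possibilities for $P$. The same kind of bound follows for the minimal polynomial of $c$, for $c$ itself, and for $g$.
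\end{proof}

\section{Super-expanders}
\label{super-expanders sec}

\begin{proof}[Proof of Theorem \ref{hyperbolic thm}]
A rank one simple group over a local field acts properly on its symmetric space or on its Bruhat--Tits tree. A non-elementary hyperbolic group acts properly on itself with a Green metric, and an elementary one acts properly on a tree of bounded degree. By Lemma \ref{examples lemma} and Proposition \ref{hyperbolic deformation prop}, $\Gamma$ has a deformation of some type $(q,K,3)$.

Let $n$ be given by Theorem \ref{local to global thm}. Fix $r$, and let $R$ be the corresponding radius. Since $(\Gamma_i)$ is residual, all but finitely many of the groups $\Gamma/\Gamma_i$ are $R$-close to $\Gamma$. These groups have $(r,R)$-maps to spaces in $\mathcal{E}(q,n)$. Let $R' \geq R$ exceed the diameters of the remaining ones. For those, a constant map is an $(r,R')$-map. Now apply Lemma \ref{assembly lemma}.
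\end{proof}

Corollary \ref{T coro} follows, since the finite quotients of a group with property (T) are expanders \cite{BHV08}.

\begin{proof}[Proof of Corollary \ref{lattice coro}]
If all simple factors have real rank one, then $\Gamma$ is finitely generated and acts properly on a product of rank one symmetric spaces. So the proof of Theorem \ref{hyperbolic thm} applies.

Conversely, let $H_1$ be a simple factor of real rank at least $2$, and let $\B$ be uniformly convex. Let $\B'$ be the $\ell^2$-sum of the spaces of mean zero functions in $L^2(H/\Gamma_i;\B)$, taken with respect to the invariant probability measures. It is uniformly convex \cite{Day41}. By irreducibility and Moore's ergodicity theorem, $\B'$ has no non-zero $H_1$-invariant vectors.

By \cite[Theorem B]{dLdlS23}, every continuous affine isometric action of $H_1$ on a uniformly convex space has a fixed point. By \cite[Theorem 1.3]{BFGM}, it follows that $\B'$ has no almost $H_1$-invariant vectors.

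If \eqref{poincare} failed for every $C$, there would be a sequence of mean zero unit vectors in the spaces $\ell^2(\Gamma/\Gamma_i;\B)$ that is asymptotically $\Gamma$-invariant. Inducing them to $H$, as in the proof that property (T) passes to lattices \cite[Theorem 1.7.1]{BHV08}, gives almost $H$-invariant vectors in $\B'$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SL2 thm}]
Let $\mathcal{G}$ be the set of $k$-marked groups that embed in $\SL_2(\mathbb{K})$ or $\PSL_2(\mathbb{K})$ for some field $\mathbb{K}$. A limit of such groups embeds in $\SL_2$ or $\PSL_2$ of an ultraproduct of the fields. So $\mathcal{G}$ is closed, and hence compact.

By Propositions \ref{hilbert deformation prop} and \ref{height prop}, every $\Gamma \in \mathcal{G}$ has a deformation of type $(2,1,4k+2)$. This type does not depend on $\Gamma$, so neither does the integer $n$ of Theorem \ref{local to global thm}.

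Fix $r$. By that theorem, each $\Gamma \in \mathcal{G}$ has an open neighborhood all of whose members have $(r,R_\Gamma)$-maps to spaces in $\mathcal{E}(2,n)$. Finitely many of these neighborhoods cover $\mathcal{G}$, and the largest of the corresponding $R_\Gamma$ works for all members of $\mathcal{G}$. Lemma \ref{assembly lemma} completes the proof.
\end{proof}

\begin{thebibliography}{dLdlS23}

\bibitem[BFGM07]{BFGM}
U.~Bader, A.~Furman, T.~Gelander and N.~Monod.
Property (T) and rigidity for actions on Banach spaces.
\emph{Acta Math.}, 198:57--105, 2007.

\bibitem[BHV08]{BHV08}
B.~Bekka, P.~de~la Harpe and A.~Valette.
\emph{Kazhdan's property (T)}. Cambridge University Press, 2008.

\bibitem[BHM11]{BHM11}
S.~Blach\`ere, P.~Ha\"{\i}ssinsky and P.~Mathieu.
Harmonic measures versus quasiconformal measures for hyperbolic groups.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 44:683--721, 2011.

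\bibitem[B\v{S}23]{BS23}
K.~Boucher and J.~\v{S}pakula.
Sobolev spaces and uniform boundary representations.
arXiv:2306.09999, 2023.

\bibitem[BP03]{BP03}
M.~Bourdon and H.~Pajot.
Cohomologie $\ell_p$ et espaces de Besov.
\emph{J. Reine Angew. Math.}, 558:85--108, 2003.

\bibitem[CWW13]{CWW13}
X.~Chen, Q.~Wang and X.~Wang.
Characterization of the Haagerup property by fibred coarse embedding into Hilbert space.
\emph{Bull. Lond. Math. Soc.}, 45:1091--1099, 2013.

\bibitem[Cot26]{Cot26}
A coarsely and uniformly universal Banach space with finite cotype.
Preprint, arXiv:2612.09743, 2026.

\bibitem[Cow83]{Cow83}
M.~Cowling.
Harmonic analysis on some nilpotent Lie groups (with application to the representation theory of some semisimple Lie groups).
In \emph{Topics in modern harmonic analysis}, Ist. Naz. Alta Mat., Rome, 1983.

\bibitem[Day41]{Day41}
M.~M. Day.
Some more uniformly convex spaces.
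\emph{Bull. Amer. Math. Soc.}, 47:504--507, 1941.

\bibitem[dLdlS23]{dLdlS23}
T.~de~Laat and M.~de~la Salle.
Actions of higher rank groups on uniformly convex Banach spaces.
arXiv:2303.01405, 2023.

\bibitem[Doo04]{Doo04}
A.~H. Dooley.
Heisenberg-type groups and intertwining operators.
\emph{J. Funct. Anal.}, 212:261--286, 2004.

\bibitem[Enf72]{Enf72}
P.~Enflo.
Banach spaces which can be given an equivalent uniformly convex norm.
\emph{Israel J. Math.}, 13:281--288, 1972.

\bibitem[FH74]{FH74}
J.~Faraut and K.~Harzallah.
Distances hilbertiennes invariantes sur un espace homog\`ene.
\emph{Ann. Inst. Fourier}, 24:171--217, 1974.

\bibitem[GZ26]{GZ26}
C.~Gartland and T.~Zheng.
Uniformly Lipschitz hyperbolic group actions on $\ell^p$.
arXiv:2609.30583, 2026.

\bibitem[GHW05]{GHW05}
E.~Guentner, N.~Higson and S.~Weinberger.
The Novikov conjecture for linear groups.
\emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 101:243--268, 2005.

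\bibitem[Jam64]{Jam64}
R.~C. James.
Weak compactness and reflexivity.
\emph{Israel J. Math.}, 2:101--119, 1964.

\bibitem[KLN06]{KLN06}
M.~Kassabov, A.~Lubotzky and N.~Nikolov.
Finite simple groups as expanders.
\emph{Proc. Natl. Acad. Sci. USA}, 103:6116--6119, 2006.

\bibitem[Kon12]{Kon12}
T.~Kondo.
CAT(0) spaces and expanders.
\emph{Math. Z.}, 271:343--355, 2012.

\bibitem[Laf08]{Laf08}
V.~Lafforgue.
Un renforcement de la propri\'et\'e (T).
\emph{Duke Math. J.}, 143:559--602, 2008.

\bibitem[Lia14]{Lia14}
B.~Liao.
Strong Banach property (T) for simple algebraic groups of higher rank.
\emph{J. Topol. Anal.}, 6:75--105, 2014.

\bibitem[LP64]{LP64}
J.-L. Lions and J.~Peetre.
Sur une classe d'espaces d'interpolation.
\emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 19:5--68, 1964.

\bibitem[Lub11]{Lub11}
A.~Lubotzky.
Finite simple groups of Lie type as expanders.
\emph{J. Eur. Math. Soc.}, 13:1331--1341, 2011.

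\bibitem[Mah62]{Mah62}
K.~Mahler.
On some inequalities for polynomials in several variables.
\emph{J. London Math. Soc.}, 37:341--344, 1962.

\bibitem[MN14]{MN14}
M.~Mendel and A.~Naor.
Nonlinear spectral calculus and super-expanders.
\emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 119:1--95, 2014.

\bibitem[MY02]{MY02}
I.~Mineyev and G.~Yu.
The Baum--Connes conjecture for hyperbolic groups.
\emph{Invent. Math.}, 149:97--122, 2002.

\bibitem[Mor00]{Mor00}
A.~Moriwaki.
Arithmetic height functions over finitely generated fields.
\emph{Invent. Math.}, 140:101--142, 2000.

\bibitem[N\v{S}16]{NS16}
B.~Nica and J.~\v{S}pakula.
Strong hyperbolicity.
\emph{Groups Geom. Dyn.}, 10:951--964, 2016.

\bibitem[Opp22]{Opp22}
I.~Oppenheim.
Banach property (T) for $\SL_n(\mathbb{Z})$ and its applications.
arXiv:2207.04407, 2022.

\bibitem[Opp23]{Opp23}
I.~Oppenheim.
Banach fixed point property for Steinberg groups over commutative rings.
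arXiv:2307.11064, 2023.

\bibitem[Yu05]{Yu05}
G.~Yu.
Hyperbolic groups admit proper affine isometric actions on $\ell^p$-spaces.
\emph{Geom. Funct. Anal.}, 15:1144--1151, 2005.

\end{thebibliography}

\end{document}
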